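\documentclass[conference]{IEEEtran}
\usepackage[cmex10]{amsmath}
\usepackage{amssymb}

\allowdisplaybreaks[3]

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SD}{\mathrm{SD}}
\newcommand{\QSD}{\mathrm{QSD}}
\newcommand{\SZK}{\mathsf{SZK}}
\newcommand{\QSZK}{\mathsf{QSZK}}

\begin{document}
\title{Polarization of Statistical Difference for Arbitrary Thresholds by $q$-ary Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The polarization lemma of Sahai and Vadhan gives a statistical zero-knowledge proof for deciding whether two samplable distributions have distance at least $\alpha$ or at most $\beta$.
It requires $\beta<\alpha^2$, and the remaining range was left open.
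We show that the problem is $\SZK$-complete, and its quantum version $\QSZK$-complete, for all constants $0<\beta<\alpha<1$.
For thresholds depending on the input length $n$, with $\alpha-\beta\ge 1/\mathrm{poly}(n)$, the classical problem is in $\SZK$ relative to every oracle if and only if
$\beta(1-\alpha)/(\alpha(\alpha-\beta))=O(\log n)$.
The reduction combines the symmetric capacities of $q$-ary channels, and a Reed-Solomon kernel makes the resulting polarization almost exponentially fast.
\end{abstract}

\section{Introduction}
Two circuits which sample distributions describe a binary-input channel.
The problem $\SD^{\alpha,\beta}$ asks whether the statistical difference of the two distributions is at least $\alpha$ or at most $\beta$.
Sahai and Vadhan proved that it is complete for statistical zero knowledge ($\SZK$) for constants $0<\beta<\alpha^2<1$~\cite{SV}.
Their polarization lemma alternates XOR and repetition, the two operations which also underlie Ar{\i}kan's channel polarization~\cite{Arikan}.
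Watrous obtained the quantum analogue under the same condition~\cite{Watrous}.
Holenstein and Renner showed that oblivious polarization, which only concatenates samples, cannot remove the condition~\cite{HR}.
Berman, Degwekar, Rothblum, and Vasudevan used the Jensen-Shannon divergence to allow $\alpha^2-\beta\ge1/\mathrm{poly}(n)$~\cite{BDRV}, and Liu gave a quantum counterpart on a smaller range~\cite{Liu}.
Membership in $\SZK$ for $\alpha^2<\beta<\alpha$ is left open by these works, even for constant thresholds.
The best previous upper bound known to us in this range is $\mathsf{AM}\cap\mathsf{coAM}$~\cite{BBM}, \cite{BDRV}.

In coding theory, Mori and Tanaka showed that polarization needs neither a binary alphabet nor a linear mapping, and that large alphabets admit fast Reed-Solomon kernels~\cite{MT}.
We use such a kernel to speed up polarization for $\SD^{\alpha,\beta}$ (Theorem~\ref{thm:speed}).
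In our main reduction, non-linear mappings turn the given channel into a family of $q$-ary channels, and a signed sum of their symmetric capacities separates the two cases.
The cost is exponential in
\begin{equation*}
\kappa:=\frac{\beta(1-\alpha)}{\alpha(\alpha-\beta)}.
\end{equation*}
The condition $\beta<\alpha^2$ is exactly $\kappa<1$.
We prove that $\kappa=O(\log n)$ is sufficient, for both distributions and quantum states (Theorem~\ref{thm:main}).
For distributions, we prove that no relativizing argument goes further (Theorem~\ref{thm:oracle}).

\section{Preliminaries}
Distributions are regarded as diagonal density matrices.
We write $H$ for the von Neumann entropy and $D(\cdot\|\cdot)$ for the relative entropy, both in nats.
The trace norm is $\|\cdot\|_1$, and $X_+$ is the positive part of a number or a Hermitian matrix $X$.

\begin{definition}
A $q$-ary channel $V$ is a family of $q$ density matrices $V_x$.
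Its symmetric capacity is
\begin{equation*}
I(V):=H\Bigl(\frac1q\sum_x V_x\Bigr)-\frac1q\sum_x H(V_x).
\end{equation*}
The statistical difference of a binary channel $W$ is $T(W):=\frac12\|W_0-W_1\|_1$.
\end{definition}

\begin{definition}
An instance of $\SD^{\alpha,\beta}$ of length $n$ is a pair of circuits which sample $W_0$ and $W_1$ from uniform bits.
It is a yes-instance if $T(W)\ge\alpha(n)$, and a no-instance if $T(W)\le\beta(n)$.
An instance of ED is a pair of circuits which sample $A$ and $B$.
It is a yes-instance if $H(A)-H(B)\ge1$, and a no-instance if $H(A)-H(B)\le-1$.
The problems $\QSD^{\alpha,\beta}$ and QED are defined in the same way with quantum circuits which prepare mixed states.
\end{definition}

Throughout, $0\le\beta<\alpha\le1$ are rational and computable in time $\mathrm{poly}(n)$, and
\begin{equation*}
\Delta:=\alpha-\beta\ge1/\mathrm{poly}(n).
\end{equation*}
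The classes $\SZK$ and $\QSZK$ consist of the promise problems with classical and quantum honest-verifier statistical zero-knowledge proofs.
We use only the following facts about them.
Completeness refers to polynomial-time many-one reductions.

\begin{lemma}\label{lem:complete}\cite{GV}, \cite{BST}, \cite{SV}, \cite{Watrous}
For every constant $\xi\in(0,1/3]$, the problems ED and $\SD^{1-\xi,\xi}$ are $\SZK$-complete, and the problems QED and $\QSD^{1-\xi,\xi}$ are $\QSZK$-complete.
\end{lemma}

The classical proofs treat circuits and simulators as black boxes.
The classical statements therefore hold relative to every oracle, with oracle gates allowed in the circuits.

The next formula is due to Frenkel.
We state it in the form of Hirche and Tomamichel.

\begin{lemma}\label{lem:frenkel}\cite{Frenkel}, \cite{HT}
For density matrices $\rho$ and $\sigma$,
\begin{equation*}
D(\rho\|\sigma)=\int_1^\infty\Bigl(\frac{\tr(\rho-s\sigma)_+}{s}+\frac{\tr(\sigma-s\rho)_+}{s^2}\Bigr)\mathrm{d}s.
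\end{equation*}
\end{lemma}

\begin{definition}
For odd $K\ge1$, let $U_K(x):=\sin(K\arcsin x)$ and $S_K(x):=U_K(x)/(Kx)$.
\end{definition}

Up to sign, $U_K$ is the Chebyshev polynomial of degree $K$.
Hence $S_K$ is an even polynomial of degree $K-1$.
From $|\sin K\theta|\le K|\sin\theta|$, and from $\sin\theta\ge2\theta/\pi$ on $[0,\pi/2]$, we have
\begin{equation}\label{eq:S}
\begin{aligned}
|S_K(x)|&\le\min\{1,1/(Kx)\}&&(0<x\le1),\\
S_K(x)&\ge1/2&&(0\le x\le1/K).
\end{aligned}
\end{equation}

\section{Polarization of statistical difference induced by $q$-ary channels}
The number $I(W)$, which is the Jensen-Shannon divergence used in~\cite{BDRV}, does not determine $T(W)$.
We obtain more information by enlarging the input alphabet.

\begin{definition}
Let $W$ be a binary channel, let $q\ge2$ be a power of two, and let $j$ be an integer with $|j|\le q/2$.
The $q$-ary channel $W^{[j]}$ sends $x\in\{0,\dotsc,q-1\}$ to $W_0$ if $x<q/2+j$, and to $W_1$ otherwise.
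Its average output is denoted by $\mu_j$.
Let
\begin{align*}
J_j&:=I(W^{[0]})-\tfrac12\bigl(I(W^{[j]})+I(W^{[-j]})\bigr)\\
&\phantom{:}=H(\mu_0)-\tfrac12\bigl(H(\mu_j)+H(\mu_{-j})\bigr).
\end{align*}
\end{definition}

For $|x|\le1$, put
\begin{align*}
\varphi(x)&:=\tfrac12(1+x)\ln(1+x)+\tfrac12(1-x)\ln(1-x)\\
&\phantom{:}=\sum_{k\ge1}\frac{x^{2k}}{2k(2k-1)}\in[0,\ln2].
\end{align*}

\begin{lemma}\label{lem:rep}
For every binary channel $W$, there is a random variable $w\in[-1,1]$ such that
\begin{equation*}
T(W)=\E|w|,\qquad J_j=\E\,\varphi(2jw/q)
\end{equation*}
for all $q$ and $j$.
\end{lemma}
\begin{IEEEproof}
Let $\mu:=(W_0+W_1)/2$ and $\delta:=(W_0-W_1)/2$.
The function
\begin{equation*}
h(s):=\tr(\delta-s\mu)_+=\max_{0\le\Pi\le1}\tr\Pi(\delta-s\mu)
\end{equation*}
is convex.
Since $-\mu\le\delta\le\mu$, it equals $-s$ for $s\le-1$ and $0$ for $s\ge1$.
Its second derivative is therefore a probability measure on $[-1,1]$.
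A random variable $w$ with this law satisfies $h(s)=\E(w-s)_+$, and $s=-1$ gives $\E w=0$.
By scaling, and by the identity $X_+=X+(-X)_+$,
\begin{equation}\label{eq:pos}
\tr(a\mu+b\delta)_+=\E(a+bw)_+
\end{equation}
for all real $a$ and $b$.
In particular, $T(W)=\|\delta\|_1=\E|w|$.

For a number $y\ge0$,
\begin{equation*}
\int_1^\infty\Bigl(\frac{(y-s)_+}{s}+\frac{(1-sy)_+}{s^2}\Bigr)\mathrm{d}s=y\ln y-y+1.
\end{equation*}
Lemma~\ref{lem:frenkel} and~\eqref{eq:pos} thus give, for $|u|\le1$,
\begin{equation*}
D(\mu+u\delta\|\mu)=\E\,(1+uw)\ln(1+uw).
\end{equation*}
The claim follows since $\mu_j=\mu+(2j/q)\delta$ and $2J_j=D(\mu_j\|\mu)+D(\mu_{-j}\|\mu)$.
\end{IEEEproof}

For a classical channel, $w$ is the posterior bias of a uniform input.
For related classical representations of quantum divergences, see~\cite{HT} and~\cite{LHC}.

We next replace $|w|$ by a polynomial.
Polynomial approximation of $|x|$, together with the dual method of moment matching used in Section~\ref{sec:limit}, comes from statistical estimation~\cite{LNS}, \cite{CL}.
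A uniform approximation would need degree of order $1/\Delta$, which can be much larger than $\kappa$.
Convexity avoids this loss.

\begin{lemma}\label{lem:poly}
Let $K$ be the least odd integer with $K\ge3200(1+\kappa)$.
There is an explicit even polynomial $P:[-1,1]\to[0,1]$, of degree at most $4K$ and with rational coefficients, such that every random variable $w\in[-1,1]$ satisfies
\begin{align*}
\E|w|\ge\alpha&\ \Longrightarrow\ \E P(w)\ge P(\alpha),\\
\E|w|\le\beta&\ \Longrightarrow\ \E P(w)\le P(\alpha)-\Delta^2/100.
\end{align*}
\end{lemma}
\begin{IEEEproof}
Let $Z:=\int_0^1S_K(x)^4\,\mathrm{d}x$, and define $P$ by
\begin{equation*}
P''=S_K^4/Z,\qquad P'(0)=0,\qquad P(1)=1.
\end{equation*}
Then $P$ is even and convex.
On $[0,1]$ we have $0\le P'\le1$, and hence $x\le P(x)\le1$.
By~\eqref{eq:S},
\begin{equation*}
\frac1{16K}\le Z\le\frac4{3K},\qquad\int_0^1xS_K(x)^4\,\mathrm{d}x\le\frac1{K^2}.
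\end{equation*}
It follows that $P(0)=\int_0^1xP''(x)\,\mathrm{d}x\le16/K$, and that $P'(x)\ge\min\{Kx,1\}/22$ on $[0,1]$.

The first implication is Jensen's inequality.
For the second, convexity gives $P(x)\le P(0)+(1-P(0))|x|$.
It therefore suffices to prove
\begin{equation*}
\Gamma:=P(\alpha)-\beta-(1-\beta)P(0)\ge\Delta^2/100.
\end{equation*}

Suppose that $\beta\ge\alpha/100$.
Then $(1-\beta)/\Delta=1+\alpha\kappa/\beta\le K/32$, so $(1-\beta)P(0)\le\Delta/2$.
Since $P(\alpha)\ge\alpha$, we obtain $\Gamma\ge\Delta/2$.

Suppose that $\beta<\alpha/100$, and let $m:=\min\{K\alpha^2,\alpha\}\ge\alpha^2$.
Integrating the bound on $P'$ gives $P(\alpha)-P(0)\ge m/44$.
From $\kappa\alpha^2\ge\beta(1-\alpha)$ and $\alpha^2\ge\alpha\beta$, we have $\beta\le(1+\kappa)\alpha^2$.
Hence $\beta\le m/100$, and $\Gamma\ge m/44-m/100\ge\alpha^2/100$.
\end{IEEEproof}

The following lemma, proved in the appendix, expresses $P$ through the functions in Lemma~\ref{lem:rep}.

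\begin{lemma}\label{lem:interp}
Let $d\ge1$, and let $q$ be the least power of two with $q\ge2^{14}d$.
Let $P$ be an even rational polynomial of degree at most $2d$ with $|P|\le1$ on $[-1,1]$.
One can compute in polynomial time rational numbers $c_0,\dotsc,c_{2d}$ with $\sum_j|c_j|\le2^{O(d)}$ such that, for $|x|\le1$,
\begin{equation*}
\Bigl|P(x)-c_0-\sum_{j=1}^{2d}c_j\varphi(2jx/q)\Bigr|\le2^{-d}.
\end{equation*}
\end{lemma}

\begin{theorem}\label{thm:main}
There are many-one reductions from $\SD^{\alpha,\beta}$ to ED and from $\QSD^{\alpha,\beta}$ to QED which run in time $2^{O(\kappa)}\mathrm{poly}(n)$ and use the given circuits as black boxes.
In particular, if $\kappa=O(\log n)$, then $\SD^{\alpha,\beta}\in\SZK$ and $\QSD^{\alpha,\beta}\in\QSZK$.
\end{theorem}
\begin{IEEEproof}
Take $K$ and $P$ from Lemma~\ref{lem:poly}.
Let $\epsilon:=\Delta^2/400$, and apply Lemma~\ref{lem:interp} with $d:=2K+\lceil\log_2(1/\epsilon)\rceil$.
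By Lemma~\ref{lem:rep}, the number $c_0+\sum_{j\ge1}c_jJ_j$ is within $\epsilon$ of $\E P(w)$.
Hence
\begin{equation*}
F:=c_0-P(\alpha)+2\epsilon+\sum_{j=1}^{2d}c_jJ_j
\end{equation*}
is at least $\epsilon$ on yes-instances and at most $-\epsilon$ on no-instances.

Regard $(4d+4)F/\epsilon$ as a linear combination of the $2d+1$ numbers $\ln2,2J_1,\dotsc,2J_{2d}$, all of which lie in $[0,2]$.
Replace each coefficient by an integer at distance at most 1.
This changes the value by at most $4d+2$.
The new value $F'$ is therefore at least $2$ on yes-instances and at most $-2$ on no-instances.

By the definition of $J_j$, the number $F'$ is an integer combination of the entropies of a uniform bit and of the states $\mu_j$, $|j|\le2d$.
The absolute values of the coefficients sum to $2^{O(d)}=2^{O(\kappa)}\Delta^{-O(1)}$.
Let $A$ be the tensor product of the states with positive coefficients, each repeated as many times as its coefficient.
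Define $B$ in the same way from the negative coefficients.
Then $H(A)-H(B)=F'$.

To prepare $\mu_j$, draw $x$ from $\log_2q$ uniform bits, run the circuit which $W^{[j]}$ assigns to $x$, and discard $x$.
This gives the reductions.
The last assertion follows from Lemma~\ref{lem:complete}.
\end{IEEEproof}

\begin{corollary}\label{cor:const}
For all constants $0<\beta<\alpha<1$, $\SD^{\alpha,\beta}$ is $\SZK$-complete and $\QSD^{\alpha,\beta}$ is $\QSZK$-complete.
\end{corollary}
\begin{IEEEproof}
For membership, apply Theorem~\ref{thm:main} to two rational constants between $\beta$ and $\alpha$.
For hardness, apply Lemma~\ref{lem:complete} with $\xi\le\min\{\beta,1-\alpha\}$.
\end{IEEEproof}

This is consistent with the impossibility result of~\cite{HR}.
The pair $(A,B)$ has a gap in entropy, and the reduction which converts it to a gap in statistical difference hashes the samples.
The composed reduction is thus not oblivious.

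\section{Speed of polarization}
Once the thresholds have been separated, the Reed-Solomon kernel of~\cite{MT} drives them to 0 and 1 almost exponentially fast in the size of the circuits.
We use a single subchannel of this kernel.

\begin{definition}
Let $q\ge4$ be a power of two, and let $t:=\lfloor(q-1)/3\rfloor$.
For a channel $V$ with input alphabet $\mathbb{F}_q$, let
\begin{equation*}
V'_u:=\frac1{q^t}\sum_{g\in\mathbb{F}_q[X],\ \deg g<t}\ \bigotimes_{a\in\mathbb{F}_q}V_{ua^t+g(a)}.
\end{equation*}
Let $P_e(V)$ be the minimum, over measurements which estimate the input, of the largest error probability over the inputs.
Let $L(V):=\max_x\|V_x-V_0\|_1$.
\end{definition}

In the terminology of~\cite{MT}, $V'$ is subchannel $q-1-t$ with the preceding symbols set to zero, and its partial distance is $q-t$.
The proof of the next lemma is the usual analysis of secret sharing by Reed-Solomon codes~\cite{MS}.

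\begin{lemma}\label{lem:RS}
We have $P_e(V')\le2^qP_e(V)^{t+1}$.
If $L(V)\le1$, then $L(V')\le2^{q+1}L(V)^{t+1}$.
\end{lemma}
\begin{IEEEproof}
Measure the $q$ factors separately.
Polynomials of degree at most $t$ form a code of distance $q-t\ge2t+1$.
Thus $u$ is recovered unless $t+1$ of the measurements fail, which proves the first bound.

For the second, write $V_x=V_0+(V_x-V_0)$ and expand $V'_u$.
Any $t$ of the symbols $ua^t+g(a)$ are jointly uniform, so the terms with at most $t$ differences do not depend on $u$.
There are at most $2^q$ other terms, each of trace norm at most $L(V)^{t+1}$.
\end{IEEEproof}

\begin{theorem}\label{thm:speed}
Assume $\kappa=O(\log n)$, and let $\theta\in(0,1)$.
There are a constant $c$ and an algorithm with the following property.
Given an instance of $\SD^{\alpha,\beta}$ or $\QSD^{\alpha,\beta}$ of length $n\ge2$ and an integer $N\ge n^c$, it outputs in time $\mathrm{poly}(N)$ two circuits with at most $N$ gates each.
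Their statistical difference is at least $1-2^{-N^\theta}$ on yes-instances and at most $2^{-N^\theta}$ on no-instances.
\end{theorem}
\begin{IEEEproof}
Since $t+1\ge q/3$, we can fix $q$ such that $\theta':=\log_q(t+1)>\theta$.
Use Theorem~\ref{thm:main} and Lemma~\ref{lem:complete} to reach the thresholds $1-\xi$ and $\xi$, where $\xi:=1/(512\log_2q)$.
Send the $\log_2q$ bits of a symbol through the resulting binary channel.
This gives a $q$-ary channel with $P_e\le1/256$ on yes-instances and $L\le1/256$ on no-instances.

Let $z$ denote $128P_e$ in the first case and $128L$ in the second.
Since $q+1\le7t$, Lemma~\ref{lem:RS} shows that the transform $V\to V'$ replaces $z$ by at most $z^{t+1}$.
After $m$ transforms, $z\le2^{-q^{\theta'm}}$, and the circuit has at most $q^mn^{O(1)}$ gates.
Choose the largest $m$ for which this bound is at most $N$.
For large $c$, we have $q^{\theta'm}\ge N^\theta$.
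Output the circuits for the inputs 0 and 1, whose statistical difference lies between $1-2P_e$ and $L/2$.
\end{IEEEproof}

\section{Limit of polarization}\label{sec:limit}
We now show that the exponential dependence on $\kappa$ in Theorem~\ref{thm:main} is necessary in the classical black-box setting.
The bound covers every alphabet and every kernel, and also reductions which query the given circuits adaptively and process the answers arbitrarily.
Earlier oracle lower bounds against $\SZK$ exploit the stability of its complete problems under small changes of the oracle~\cite{BDV}.
Here the two cases differ noticeably, so we need smoothness of high order.

The hard instances are mixtures of binary symmetric channels.
Their biases are drawn from the following laws, which are constructed in the appendix.

\begin{lemma}\label{lem:moments}
If $\kappa\ge5120$, there are symmetric probability laws $\pi_0$ and $\pi_1$ on $[-1,1]$ such that
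\begin{equation*}
\E_{\pi_1}|w|\ge\alpha+\Delta^2/2,\qquad\E_{\pi_0}|w|\le\beta-\Delta^2/2,
\end{equation*}
and $|\E_{\pi_1}w^k-\E_{\pi_0}w^k|\le2^{-\kappa/5120}$ for all $k\ge0$.
\end{lemma}

\begin{lemma}\label{lem:smooth}
Let $z_1,\dotsc,z_\ell\in\{\pm1\}$ be independent with mean $w$.
Suppose that, for every value of these signs,
\begin{equation*}
p(y)=a_0(y)+\sum_{i=1}^\ell a_i(y,z_i)
\end{equation*}
is a distribution on a finite set, where all terms are non-negative.
Suppose also that $\sum_ya_i(y,1)=\sum_ya_i(y,-1)=h_i$ for $i\ge1$.
Then $\E H(p)$ is a polynomial $\sum_kG_kw^k$ with
\begin{equation*}
\sum_{k\ge2}|G_k|\le2\sum_{i=1}^\ell h_i.
\end{equation*}
\end{lemma}
\begin{IEEEproof}
The expectation is a finite sum whose weights are polynomials in $w$.
For $p\ge0$,
\begin{equation*}
-p\ln p=\int_0^\infty\frac{1-e^{-sp}-p(1-e^{-s})}{s^2}\,\mathrm{d}s,
\end{equation*}
since both sides vanish at 0 and 1 and have second derivative $-1/p$.
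Fix $y$.
As $\E p(y)$ is affine in $w$, only
\begin{equation}\label{eq:laplace}
\E\,e^{-sp(y)}=e^{-sa_0(y)}\prod_{i=1}^\ell(u_i+wv_i)
\end{equation}
contributes to the coefficients of degree at least two.
Here $u_i$ and $v_i$ are half the sum and half the difference of $e^{-sa_i(y,1)}$ and $e^{-sa_i(y,-1)}$.
They satisfy $0\le u_i\le1-|v_i|$ and $\sum_i|v_i|\le sb_y$, where
\begin{equation*}
b_y:=\frac12\sum_{i=1}^\ell\bigl(a_i(y,1)+a_i(y,-1)\bigr).
\end{equation*}

The coefficients of~\eqref{eq:laplace} are bounded in absolute value by those of $\prod_i(1-|v_i|+w|v_i|)$.
In this product, the coefficients of degree at least two sum to the probability of at least two successes in independent trials with success probabilities $|v_i|$.
That probability is at most $\min\{1,s^2b_y^2\}$.
The contribution of $y$ to $\sum_{k\ge2}|G_k|$ is therefore at most
\begin{equation*}
\int_0^\infty\frac{\min\{1,s^2b_y^2\}}{s^2}\,\mathrm{d}s=2b_y.
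\end{equation*}
Finally, $\sum_yb_y=\sum_ih_i$.
\end{IEEEproof}

\begin{definition}
For a law $\pi$ on $[-1,1]$ and an integer $M$, a random table $f\sim\pi$ is generated as follows.
Draw $w_1,\dotsc,w_M$ independently from $\pi$.
For each $(b,r)\in\{0,1\}\times\{1,\dotsc,M^2\}$, independently draw a uniform label $c\in\{1,\dotsc,M\}$ and a sign $z$ with mean $w_c$, and set
\begin{equation*}
f(b,r):=(c,(-1)^bz).
\end{equation*}
Let $W^f_b$ be the distribution of $f(b,r)$ for uniform $r$.
A $Q$-sampler $A$ is a randomized algorithm which reads at most $Q$ entries of $f$, possibly adaptively, and outputs at most $Q$ bits.
Its output distribution for a fixed $f$ is denoted by $A^f$.
\end{definition}

\begin{lemma}\label{lem:hybrid}
Let $\pi_0$ and $\pi_1$ be symmetric laws whose moments of each order differ by at most $\eta$.
For every $Q$-sampler $A$ with $1\le Q\le M$,
\begin{multline*}
\bigl|\E_{f\sim\pi_1}H(A^f)-\E_{f\sim\pi_0}H(A^f)\bigr|\\
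\le2Q\eta+\frac{2Q^2(Q+2+2\ln M)}{M}.
\end{multline*}
\end{lemma}
\begin{IEEEproof}
Change the law of $w_c$ from $\pi_0$ to $\pi_1$ for one $c$ at a time.
Consider the step for a label $c$.
Whatever the biases are, each newly read entry has a uniform label independent of the past.
Averaged over $f$, the sampler therefore reads an entry with label $c$ with probability at most $Q/M$.
It reads two distinct such entries with probability at most $Q^2/M^2$.

Let $A_c$ run $A$, but stop with a special symbol upon meeting a second entry with label $c$.
Let $\epsilon_f$ be the probability of this event for a fixed $f$.
Fano's inequality gives
\begin{equation*}
|H(A^f)-H(A_c^f)|\le\epsilon_f(Q+2-\ln\epsilon_f).
\end{equation*}
The right-hand side is concave and increasing on $[0,1]$.
Under either law of $w_c$, its mean is thus at most $Q^2(Q+2+2\ln M)/M^2$.

Now condition on all labels, and on the signs of all entries whose label is not $c$.
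These data are independent of $w_c$.
Given $w_c$, the remaining signs $z_1,\dotsc,z_\ell$ are independent with mean $w_c$.
For each outcome of the coins of $A_c$, the first entry with label $c$ which it reads, if any, is now determined.
The output depends on no remaining sign other than the sign of that entry.

Hence $A_c^f$ has the form in Lemma~\ref{lem:smooth}, and $\sum_ih_i$ is the conditional probability of reading an entry with label $c$.
The moments of orders 0 and 1 agree.
After averaging over the conditioning, the change in $\E H(A_c^f)$ is therefore at most $2\eta Q/M$.
Adding the two errors from stopping and summing over $c$ proves the lemma.
\end{IEEEproof}

\begin{theorem}\label{thm:oracle}
The problem $\SD^{\alpha,\beta}$ belongs to $\SZK$ relative to every oracle if and only if $\kappa=O(\log n)$.
\end{theorem}
\begin{IEEEproof}
Sufficiency follows from Theorem~\ref{thm:main} and the relativized Lemma~\ref{lem:complete}.
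Suppose that $\kappa/\log n$ is unbounded.
By the same lemma, it suffices to construct an oracle relative to which no polynomial-time machine reduces $\SD^{\alpha,\beta}$ to ED.
We defeat the clocked oracle machines one at a time, fixing finitely many oracle bits at each stage.

Consider one machine.
Choose $n$ such that both $n$ and $\kappa/\log n$ are sufficiently large.
Let $k:=\lfloor n^{1/4}\rfloor$ and $M:=2^k$.
Store a table $f$ at oracle strings of length $\Theta(k)$ which have not yet been fixed, and set the other unfixed bits to zero.
The circuits $r\mapsto f(0,r)$ and $r\mapsto f(1,r)$ have descriptions of length $O(k^2\log k)$, which we pad to length $n$.
Running the machine on this instance, and then running one of its two output circuits, defines $Q$-samplers $A$ and $B$ with $Q=\mathrm{poly}(n)$.
A malformed output is treated as a pair of constant circuits.
Put
\begin{equation*}
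X(f):=H(A^f)-H(B^f),\qquad|X(f)|\le Q+1.
\end{equation*}

Take $\pi_0$ and $\pi_1$ from Lemma~\ref{lem:moments}.
Given the biases, $W_0^f$ and $W_1^f$ are empirical distributions of $M^2$ samples each.
They come from two distributions on $2M$ points whose statistical difference is $M^{-1}\sum_c|w_c|$.
By the Cauchy-Schwarz inequality, each empirical distribution has expected $\ell_1$ error at most $\sqrt{2/M}$.
Also, $M^{-1}\sum_c|w_c|$ has variance at most $1/M$.
Hence
\begin{equation*}
\E_{f\sim\pi_i}\bigl|T(W^f)-\E_{\pi_i}|w|\bigr|\le3/\sqrt M.
\end{equation*}
By Markov's inequality, $f\sim\pi_1$ gives a yes-instance and $f\sim\pi_0$ gives a no-instance, each except with probability $6/(\Delta^2\sqrt M)=n^{-\omega(1)}$.

If the machine were correct for every $f$ satisfying the promise, we would have
\begin{equation*}
\E_{f\sim\pi_1}X(f)-\E_{f\sim\pi_0}X(f)\ge2-n^{-\omega(1)}.
\end{equation*}
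Lemma~\ref{lem:hybrid}, applied to $A$ and $B$, bounds the left-hand side by $4Q\,2^{-\kappa/5120}+n^{-\omega(1)}$.
This is less than 1 by the choice of $n$.
The machine therefore fails for some $f$ satisfying the promise.
Fix that table, together with all oracle strings of length at most the running time of the two samplers.
Later stages then preserve the failure.
\end{IEEEproof}

\begin{example}
Let $\beta=1/2$ and $\Delta\le1/4$.
Then $\kappa=\Theta(1/\Delta)$.
A gap $\Delta=\Omega(1/\log n)$ puts the problem in $\SZK$, whereas a gap $\Delta=o(1/\log n)$ puts it outside $\SZK$ relative to some oracle.
In contrast, every inverse-polynomial gap suffices for the Jensen-Shannon divergence~\cite{BDRV}.
For another case, let $\alpha=1/n$.
The earlier results require $\beta<1/n^2$.
Theorem~\ref{thm:main} allows $\beta=O((\log n)/n^2)$, and Theorem~\ref{thm:oracle} shows that no relativizing proof allows a larger order.
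\end{example}

\section{Conclusion}
Statistical difference and trace distance can be polarized for any two distinct constant thresholds.
For varying thresholds, the black-box cost in the classical case is exponential in $\kappa$, and relativizing proofs of membership in $\SZK$ reach exactly $\kappa=O(\log n)$.
The negative result is an oracle result.
Proving it without an oracle would imply $\mathsf{P}\ne\mathsf{NP}$, since the problem is in $\mathsf{AM}$.
We have not proved a matching lower bound against $\QSZK$.

\appendix
\begin{IEEEproof}[Proof of Lemma~\ref{lem:interp}]
Let $L_j$ be the Lagrange basis polynomials for the nodes $v_j:=j/(2d)$, $|j|\le2d$.
The sum of the absolute values of all their coefficients is at most
\begin{equation*}
\sum_{|j|\le2d}\frac{2^{4d}(2d)^{4d}}{(2d+j)!\,(2d-j)!}=\frac{(8d)^{4d}}{(4d)!}\le(2e)^{4d}=:\Lambda.
\end{equation*}
Write $P(x)=\sum_{k=0}^dp_kx^{2k}$.
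Interpolating $P$ at these nodes shows that $\sum_k|p_k|\le\Lambda$.

Let $r:=4d/q\in(2^{-13},2^{-12}]$, and fix $x\in[-1,1]$.
On $|v|\le1$, the function $v\mapsto\varphi(rxv)$ differs from its Taylor polynomial of degree $4d$ by at most $r^{4d}$.
Interpolation reproduces that polynomial.
Let $\lambda_{k,j}$ be the coefficient of $v^{2k}$ in $L_j$.
Then, for $1\le k\le d$,
\begin{equation*}
\Bigl|\sum_{|j|\le2d}\lambda_{k,j}\varphi(2jx/q)-\frac{(rx)^{2k}}{2k(2k-1)}\Bigr|\le\Lambda r^{4d}.
\end{equation*}
Recall that $\varphi$ is even and $\varphi(0)=0$.
Set $c_0:=p_0$ and
\begin{equation*}
c_j:=\sum_{k=1}^d2k(2k-1)\,p_k\,r^{-2k}(\lambda_{k,j}+\lambda_{k,-j}).
\end{equation*}
The total error is at most
\begin{equation*}
4d^2\Lambda^2r^{2d}\le\bigl(4(2e)^8r^2\bigr)^d\le2^{-d}.
\end{equation*}
Moreover, $\sum_j|c_j|\le1+4d^2\Lambda^2r^{-2d}=2^{O(d)}$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:moments}]
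Let
\begin{equation*}
\lambda:=\max\{0,2\beta-\alpha\},\quad
a:=\frac{\alpha-\lambda}{1-\lambda},\quad
b:=\frac{\beta-\lambda}{1-\lambda}.
\end{equation*}
If $\lambda=0$, then $\Delta\ge\alpha/2$, and so $b/a^2\ge\kappa/2$.
Otherwise, $b/a^2=(1-\lambda)/(4\Delta)\ge\kappa/4$.
Let $K$ be the largest odd integer with $K\le\kappa/5120$, and put $x:=8a$.
In both cases,
\begin{equation}\label{eq:choice}
20Kx^2\le b,\qquad Kx\le\frac{b}{160a}\le\frac1{160}.
\end{equation}

Let $U:=U_{2K+1}$.
Its zeros are $x_j:=\sin(\pi j/(2K+1))$, $|j|\le K$.
For $j\ge1$, they satisfy $x_j\ge2j/(3K)\ge2x$ and $|U'(x_j)|\ge2K+1$.
Let $g$ be an even polynomial of degree at most $K+1$.
The even polynomial $(g-g(0))S_K$ has degree at most $2K$.
Lagrange interpolation at the zeros of $U$, with the terms $j$ and $-j$ combined, gives
\begin{equation}\label{eq:quad}
g(x)-g(0)=\sum_{j=1}^K\sigma_j\bigl(g(x_j)-g(0)\bigr),
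\end{equation}
where
\begin{equation*}
\sigma_j:=\frac{2xU(x)}{U'(x_j)(x^2-x_j^2)}\cdot\frac{S_K(x_j)}{S_K(x)}.
\end{equation*}
We have $|U(x)|\le(2K+1)x$ and $x_j^2-x^2\ge3x_j^2/4$.
Together with~\eqref{eq:S}, this gives $|\sigma_j|\le16x^2/(3Kx_j^3)$.
By~\eqref{eq:choice},
\begin{align*}
\sum_j|\sigma_j|x_j&\le12Kx^2\sum_{j\ge1}j^{-2}\le20Kx^2\le b,\\
\sum_j|\sigma_j|&\le20Kx^2/x_1\le30K^2x^2\le1.
\end{align*}

Write $[y]$ for the point mass at $y$, and $\sigma_j^\pm:=(\pm\sigma_j)_+$.
With $Z:=1+\sum_j|\sigma_j|\in[1,2]$, define the probability laws
\begin{align*}
\nu_1&:=\frac1Z\Bigl([x]+\sum_j\bigl(\sigma_j^-[x_j]+\sigma_j^+[0]\bigr)\Bigr),\\
\nu_0&:=\frac1Z\Bigl([0]+\sum_j\bigl(\sigma_j^+[x_j]+\sigma_j^-[0]\bigr)\Bigr)
\end{align*}
on $[0,1]$.
By~\eqref{eq:quad}, their even moments agree up to order $K+1$.
The mean of $\nu_1$ is at least $4a$, and the mean of $\nu_0$ is at most $b$.

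To draw $w$ from $\pi_i$, let $|w|$ be 1 with probability $\lambda$ and half of a sample from $\nu_i$ otherwise, and attach a uniform sign.
Odd moments vanish, and even moments agree up to order $K+1$.
For even $k\ge K+3$, the atoms at $\pm1$ cancel, so the moments differ by at most $2^{-k}\le2^{-\kappa/5120}$.
Finally,
\begin{align*}
\E_{\pi_1}|w|&\ge\lambda+2(1-\lambda)a=\alpha+(\alpha-\lambda),\\
\E_{\pi_0}|w|&\le\lambda+(1-\lambda)b/2=\beta-(\beta-\lambda)/2.
\end{align*}
Here $\alpha-\lambda\ge\Delta$.
Since $b\ge a^2$, we also have $\beta-\lambda\ge(\alpha-\lambda)^2\ge\Delta^2$.
\end{IEEEproof}

\end{document}
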